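# Coherence of the sheaf of iterated integrals on a $p$-adic curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Berkovich's sheaf of $p$-adic iterated integrals is a coherent sheaf of rings on every smooth analytic curve over a finite extension of $\mathbb Q_p$. This answers a question of Berkovich for such curves. The main point is that the solutions of an overdetermined system of equations in iterated integrals cannot accumulate at a point of type 2. We deduce this from the semicontinuity of Harder–Narasimhan polygons on the Fargues–Fontaine curve, together with an argument of Langton type which controls the monodromy along annuli.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Review of Berkovich's integration theory. 4. Vector bundles attached to filtered modules. 5. Common zeros near a point of type 2. 6. Coherence of the sheaf of iterated integrals.

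## 1. Introduction

Let $p$ be a prime, $k$ a finite extension of $\mathbb Q_p$ and $X$ a smooth $k$-analytic curve in the sense of Berkovich. This article is about the linear relations between iterated integrals on $X$.

An analytic one-form on $X$ need not have an analytic primitive, even locally. Extending the work of Coleman [Col82], Berkovich constructed in [Ber07], on every smooth analytic space over a closed subfield of $\mathbb C_p$, a sheaf of rings $\mathcal S_X\supset\mathcal O_X$ in which closed one-forms have local primitives. It depends on a $k$-algebra $K$ of constants and on the value $\lambda=\operatorname{Log}p\in K$. The two basic choices are $K=k$, which fixes a branch of the logarithm, and the polynomial ring $K=k_{\operatorname{Log}}=k[\lambda]$, which gives the universal branch. In the introduction of his book, Berkovich asks whether $\mathcal S_X$ is coherent for such $K$, that is, whether Oka's theorem survives the adjunction of all iterated integrals. Our main result gives the answer for curves over $p$-adic fields.

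**Theorem A.** *Let $k$ be a finite extension of $\mathbb Q_p$, let $K=k$ or $K=k_{\operatorname{Log}}$, and let $X$ be a smooth $k$-analytic curve. Then $\mathcal S_X$ is a coherent sheaf of rings, both for the étale topology and for the usual one.*

There is no hypothesis on $p$ or on the reduction of $X$. We do not treat higher dimensions, or ground fields of infinite degree over $\mathbb Q_p$.

Let us describe the obstacle. The stalk of $\mathcal S_X$ is $\mathcal O_{X,z}\otimes K$ at a rigid point $z$, whereas at a point of type 2 it has infinite transcendence degree over $\mathcal O_X$. Coherence links the two, and so it has arithmetic content. For example, take $K=k$, $f_1=\operatorname{Log}T$ and $f_2=\operatorname{Log}(1-T)$. At the Gauss point of the line, the relations between $f_1$ and $f_2$ are generated by $(f_2,-f_1)$. At a common zero there is the further relation $(f_2/f_1,-1)$. Coherence thus forbids common zeros to accumulate at the Gauss point. In particular it implies the Manin–Mumford theorem for the line $T_1+T_2=1$ in $\mathbb G_m^2$.

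In general, finitely many iterated integrals near a point $x$ of type 2 are polynomials, with analytic coefficients, in the coordinates of a unipotent Albanese map $j$ with values in a unipotent group $U$ (see §3.3). The technical result that we need is the following.

**Theorem B.** *Let $F_1,\dots,F_a\in\mathcal O_{X,x}\otimes\mathcal O(U)\otimes K$ generate an ideal of height at least $2+\dim K$. Then $F_1(j),\dots,F_a(j)$ have no common zero over $\bar k$ in some neighbourhood of $x$.*

For $K=k$, this says that two iterated integrals without a common factor have no common zero near $x$.

The closest earlier results are the $p$-adic proofs of the Manin–Mumford conjecture by Raynaud, Coleman and Buium [Ray83, Col87, Bui96], and their recent extensions. Dogra and Pandit [DP26] treat the Zilber–Pink conjecture for curves in abelian varieties, using a large prime of good reduction. Dogra and Saha [DS26] treat unramified points in higher dimension. For iterated integrals, functional transcendence [Dog19] controls intersections of positive dimension, and Betts [Bet23] bounds the number of $\mathbb Q_p$-rational zeros in a residue disc. Theorem B concerns isolated zeros of unbounded degree and ramification, and it allows analytic coefficients. It must also cover zeros which approach $x$ through an annulus, where the integrals are not analytic.

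The proof goes as follows. Each common zero $z$ gives a nonzero section of a vector bundle on the Fargues–Fontaine curve. The hypothesis on the height lets us arrange that the corresponding bundle at $x$ has only negative slopes, and we want to contradict semicontinuity. If $z$ lies in an annulus with coordinate $T$, however, the bundle involves a monodromy operator multiplied by the rational number $v(T(z))$. These numbers tend to $0$ in $\mathbb R$ but may be unbounded in $\mathbb Q_p$, so the bundles do not form a bounded family as they stand. We correct this by a change of lattice.

Several ideas are borrowed. The description of iterated integrals by a Frobenius equation is that of Besser and Kim [Bes02, Kim09]. Section 4 adapts the proof by Fargues and Fontaine [FF18] that weakly admissible modules are admissible; for imperfect residue fields, see Brinon [Bri06]. Semicontinuity is used as in the proof that admissible loci are open [Har13, KL15]. The dimension count of §5.2 is familiar from estimates for greatest common divisors [CZ05]. The change of lattice follows Langton [Lan75] and Laffaille [Laf80].

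## 2. Preliminaries

### 2.1. General conventions

We write $\mathcal O_k$, $\pi$ and $\mathbb F_q$ for the ring of integers, a uniformizer and the residue field of $k$, and we fix $\bar k\subset\mathbb C_p$. The valuations $v$ and $v_k$ satisfy $v(p)=v_k(\pi)=1$. Tensor products are over $k$ unless indicated.

Either $K=k$ and $\lambda\in k$, or $K=k[\lambda]$. We put $\delta=\dim K\in\{0,1\}$. The logarithm with $\log p=0$ is written $\log$, and $\operatorname{Log}T=\log T+v(T)\lambda$.

The unit ideal has height $\infty$. We write $\mathcal O_y$ and $\mathcal S_y$ for ordinary stalks, and $\mathcal O_{\bar y}$ and $\mathcal S_{\bar y}$ for étale stalks. If $y$ is a non-rigid point of a smooth curve, then $\mathcal O_y$ is a field and $\mathcal O_{\bar y}$ is its algebraic closure. The ordinary stalk of an étale sheaf consists of the Galois invariants in the étale stalk [Ber93, §4.2]. For sheaves of $\mathbb Q$-vector spaces, taking invariants is exact.

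### 2.2. Unipotent connections

Let $\omega_1,\dots,\omega_b$ be one-forms and let $n\geq1$. Let $\mathfrak u$ be the free nilpotent Lie algebra of class $n$ over $k$ on generators $Z_1,\dots,Z_b$, and let $U$ be the corresponding unipotent group. Put $\omega=\sum Z_i\omega_i$. Every representation of $U$ carries the connection $\nabla=d-\omega$. For the regular representation $\mathcal O(U)$, this is the derivation that commutes with evaluation at any solution $j$ of $dj\,j^{-1}=\omega$.

**Lemma 2.1.** *Let $d:A\to\Omega$ be a derivation of a $k$-algebra such that $\Omega=dA+\sum k\omega_i$. Let $G$ be a unipotent group over $k$ and $\eta\in\operatorname{Lie}G\otimes\Omega$. There are $h\in G(A)$ and $Z_i'\in\operatorname{Lie}G$ with*
$$\eta=dh\,h^{-1}+h\Big(\sum Z_i'\omega_i\Big)h^{-1}.$$

*Proof.* By induction, solve the problem modulo a central $\mathbb G_a$ and lift the solution. The error is a central one-form. Write it as $da+\sum c_i\omega_i$, and absorb $a$ in $h$ and $c_i$ in $Z_i'$. ∎

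**Lemma 2.2.** *Let $F\supset k$ be a differential field with constants $F_0$. Suppose that the $\omega_i$ are defined over $F$ and are $F_0$-linearly independent modulo $dF$. If $V$ is a representation of $U$ over $F_0$, every $\nabla$-stable subspace of $F\otimes_{F_0}V$ comes from a subrepresentation of $V$. In particular $F\otimes\mathcal O(U)$ is differentially simple.*

*Proof.* We may assume that $V$ has finite dimension. We first show by induction that every horizontal vector $w$ lies in $V^U$. Applying the induction hypothesis to $V/V^U$, we write $w=w_1+w_0$ with $w_1\in V$, $Z_iw_1\in V^U$ and $w_0\in F\otimes_{F_0}V^U$. Then $dw_0=\sum(Z_iw_1)\omega_i$. Independence gives $Z_iw_1=0$ and $dw_0=0$, as wanted.

A nonzero $\nabla$-stable subspace is unipotent, so it contains a nonzero horizontal vector. We divide by this vector and conclude by induction. For $V=\mathcal O(U)$, the invariant vectors are the constants, which gives the last assertion. ∎

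### 2.3. Differential modules and flatness

**Lemma 2.3.** *Let $R$ be a Noetherian, differentially simple $k$-algebra whose constants are algebraic over $k$. Let $M$ be a differential $R\otimes K$-module. Suppose that $M$ is torsion-free over $K$ and is a union of finitely generated differential submodules. Then $M$ is flat over $R\otimes K$.*

*Proof.* We may assume that $M$ is finitely generated. Let $R_0$ be the field of constants and $\mathfrak p$ a prime of $K$. The differential ideals of $R\otimes\kappa(\mathfrak p)$ are extended from $R_0\otimes\kappa(\mathfrak p)$, which is a finite product of fields. The Fitting ideals of $M\otimes_K\kappa(\mathfrak p)$ are differential ideals, so they are generated by idempotents and this module is projective. Since $M$ is flat over $K$, the fibrewise criterion of flatness applies. ∎

## 3. Review of Berkovich's integration theory

### 3.1. The sheaf $\mathcal S_X$

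We use the following part of [Ber07, Theorem 1.6.1].

**Theorem 3.1** (Berkovich). *Every smooth $k$-analytic curve $X$ carries an étale sheaf of rings $\mathcal S_X\supset\mathcal O_X\otimes K$, torsion-free over $K$, with a derivation $d:\mathcal S_X\to\mathcal S_X\otimes_{\mathcal O_X}\Omega^1_X$. It has the following properties.*

1. *The map $d$ is surjective. Its kernel is $\mathfrak c_X\otimes K$, where $\mathfrak c_X=\ker(d|_{\mathcal O_X})$.*
2. *One has $\mathcal S_X=\bigcup\mathcal S^i_X$, where $\mathcal S^0_X=\mathcal O_X$ and the $\mathcal O_X$-module $\mathcal S_X^{i+1}$ is generated by the local sections $f$ with $df\in\mathcal S^i_X\otimes_{\mathcal O_X}\Omega^1_X$.*
3. *The sheaves $\mathcal S_X$ are stable under pullback, and $\operatorname{Log}T\in\mathcal S(\mathbb G_m)$.*

On a connected curve, the sections of $\mathfrak c_X$ form a finite extension of $k$. The three properties persist for curves over a finite extension of $k$, so we may enlarge $k$ freely.

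By property 2 and induction, any finite subset of $\mathcal S_{\bar y}$ lies in the $\mathcal O_{\bar y}$-span of the entries of a column vector $\mathbf f$ such that
$$d\mathbf f=\eta\,\mathbf f,\qquad \eta\text{ a strictly triangular matrix of analytic one-forms.}\tag{3.1}$$

**Corollary 3.2.** *The ring $\mathcal S_{\bar y}$ is flat over $\mathcal O_{\bar y}\otimes K$. If $y$ lies on the skeleton of an annulus with coordinate $T$, it is flat over the polynomial ring $\mathcal O_{\bar y}[L]\otimes K$, where $L\mapsto\operatorname{Log}T$.*

*Proof.* We apply Lemma 2.3, using (3.1). For the second assertion, Lemma 2.2 reduces us to showing that $dT/T$ is not exact in $\mathcal O_{\bar y}$, or equivalently, by taking traces, in $\mathcal O_y$. A primitive would be bounded near $y$. But every neighbourhood of $y$ contains a residue disc of some circle $|T|=\text{constant}$, and $\log T$ is unbounded on such a disc. ∎

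### 3.2. Neighbourhoods of a point of type 2

Let $x\in X$ be of type 2. After a finite extension of $k$, the germ $(X,x)$ is the germ at the Gauss point of a smooth projective curve $\mathcal X/\mathcal O_k$ with geometrically connected fibres [Ber07, §2.2]. One obtains a basis of neighbourhoods of $x$ by removing closed discs from finitely many residue classes. The completed residue field $H=\mathcal H(x)$ is discretely valued. It has uniformizer $\pi$, and its residue field $\kappa$ is the function field of the special fibre.

Let $D\subset\mathcal X$ be a nonempty disjoint union of sections. Let $A\subset\mathcal O_x$ be the ring of overconvergent functions on the complement of the residue classes of $D$. The space $\Omega^1_A/dA$ is the algebraic de Rham cohomology of $(\mathcal X\setminus D)_k$ [BC94], and the eigenvalues of Frobenius on it are Weil numbers of weight 1 or 2. We choose algebraic forms $\omega_1,\dots,\omega_b$ representing a basis.

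**Lemma 3.3.** *The field of constants of $H$ is $k$, and the $\omega_i$ are linearly independent modulo $dH$.*

*Proof.* Suppose that $df=\sum c_i\omega_i$ with $c_i\in k$ and, after scaling, $f\in\mathcal O_H$. At a closed point $P$ of the special fibre, choose a parameter $t$, which we take to be an equation of $D$ if $P\in D$. Expand $f$ in the $\pi$-adic completion of $\mathcal O_{k_P}((t))$, where $k_P/k$ is the unramified extension attached to $P$.

The equation shows that this expansion has no polar part if $P\notin D$, and a pole of order at most a fixed integer $\nu$ if $P\in D$. So $f\bmod\pi$ is a section of $\mathcal O(\nu D)$ on the special fibre. Taking $\nu$ large, we can lift this section, subtract it, divide by $\pi$ and repeat. We obtain $f\in H^0(\mathcal X,\mathcal O(\nu D))$. Hence all $c_i$ vanish and $f\in k$. ∎

### 3.3. The stalks

We call $x$ a *standard point* in two cases:

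- $x$ is the Gauss point of a pair $(\mathcal X,D)$, with the forms $\omega_i$ above;
- $x$ is a point of type 3 on the skeleton of an annulus, with $b=1$ and $\omega_1=dT/T$.

For any $n$, successive integration gives $j\in U(\mathcal S_x)$ with $dj\,j^{-1}=\omega$. It is unique up to right multiplication by $U(K)$. Put
$$\mathscr P=\mathcal O_x\otimes\mathcal O(U)\otimes K.$$
This is a polynomial ring over the field $\mathcal O_x$. By Lemmas 2.2, 2.3 and 3.3, the evaluation map $\mathscr P\to\mathcal S_{\bar x}$, $F\mapsto F(j)$, is flat.

**Proposition 3.4.** *If $x$ is of type 1 or 4, then $\mathcal S_{\bar x}=\mathcal O_{\bar x}\otimes K$. Suppose that $x$ is of type 2 or 3, and let $f_1,\dots,f_a\in\mathcal S_{\bar x}$. After passing to an étale neighbourhood and enlarging $k$, the point $x$ is standard and, for suitable $n$, all $f_i$ lie in the image of $\mathscr P$.*

*Proof.* A point of type 1 or 4 has a basis of étale neighbourhoods which are open discs. Every germ of a one-form therefore has an analytic primitive, and the first assertion follows from Theorem 3.1.

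In the other cases choose $\mathbf f$ and $\eta$ as in (3.1), and pass to an étale neighbourhood on which all these data are defined. We may assume that $x$ is standard. For type 2, we choose $D$ so large that $\eta$ has entries in $\Omega_A^1$. Apply Lemma 2.1 to $A$, or to $\mathcal O_x$ for type 3. We get $d(h^{-1}\mathbf f)=(\sum Z_i'\omega_i)h^{-1}\mathbf f$. For large $n$, the rule $Z_i\mapsto Z_i'$ defines a representation of $U$. The vector $j^{-1}h^{-1}\mathbf f$ is then constant, so its entries lie in $K$ once $k$ is enlarged. ∎

### 3.4. The Frobenius equation

Let $x$ be the Gauss point of $(\mathcal X,D)$. Let $T$ be a rational function on $\mathcal X$ which is regular, invertible and étale along the special fibre of $\mathcal X\setminus D$. There is a unique $k$-linear lift $\phi:A\to A$ of the $q$-power Frobenius with $\phi(T)=T^q$. It comes from a morphism between neighbourhoods of $x$, and it extends to $H$.

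**Proposition 3.5.** *After multiplying $j$ on the right by an element of $U(K)$, there are $h\in U(A)$ and $\Phi\in\operatorname{Aut}U$ such that $\phi^*j=h\,\Phi(j)$ near $x$. Moreover:*

*(a) On all but finitely many residue classes, $j$ is analytic.*

*(b) Suppose that $T$ is a coordinate on the residue class of a point of $D$. On some annulus $0<v(T)<\epsilon$ in this class, one has*
$$j=j^{\rm an}\exp(\operatorname{Log}T\cdot N_0),\qquad j^{\rm an}(T^q)=h\,\Phi(j^{\rm an}),\qquad\Phi(N_0)=qN_0,$$
*with $j^{\rm an}$ analytic and $N_0\in\mathfrak u$.*

*Proof.* Apply Lemma 2.1 to $\phi^*\omega$, and let $\Phi$ be the endomorphism $Z_i\mapsto Z_i'$ of $U$. On the abelianization it is the transpose of Frobenius. So $\Phi$ is an automorphism, and none of its eigenvalues on $\mathfrak u$ is a root of unity.

Let $k'/k$ be finite unramified, with Frobenius $\sigma$. Induction along the central series shows that
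$$c\longmapsto\Phi(c)\sigma(c)^{-1}\ \text{ is bijective on both }U(k')\text{ and }U(k'\otimes K).\tag{3.2}$$
The functions $\phi^*j$ and $h\Phi(j)$ satisfy the same differential equation, so $\phi^*j=h\Phi(j)c_0$ with $c_0\in U(K)$. Replace $j$ by $jc$, where $\Phi(c)c^{-1}=c_0$. This gives the first assertion.

(a) Almost every residue class lies in the region where the Frobenius equation holds. Such a class is an open disc over some $k'$, and $\phi$ preserves it and acts on $k'$ by $\sigma$. On this disc $j=j_1c$, with $j_1$ analytic and $c\in U(k'\otimes K)$. The Frobenius equation shows that $\Phi(c)\sigma(c)^{-1}$ is analytic, hence lies in $U(k')$. By (3.2), $c\in U(k')$.

(b) Lemma 2.1 on the annulus gives $j=j_1\exp(\operatorname{Log}T\cdot N_1)c$, with $j_1$ analytic and $c\in U(K)$. The map $\phi$ is $T\mapsto T^q$ there. By Corollary 3.2, the Frobenius equation is an identity of polynomials in $L=\operatorname{Log}T$. Setting $L=0$ shows, as in (a), that $c\in U(k)$. Take $j^{\rm an}=j_1c$ and $N_0=c^{-1}N_1c$. The two remaining formulas follow from the same identity. ∎

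## 4. Vector bundles attached to filtered modules

### 4.1. The Fargues–Fontaine curve

Fix a compatible system $p^\flat\in\mathbb C_p^\flat$ of $p$-power roots of $p$. Let $(R,R^+)$ be a perfectoid pair over $\mathbb C_p$. Let $\mathcal Y_R$ be the locus $\pi[p^\flat]\neq0$ in $\operatorname{Spa}W_{\mathcal O_k}(R^{\flat+})$, with its $k$-linear Frobenius $\varphi$. Put $\mathrm{FF}_R=\mathcal Y_R/\varphi^{\mathbb Z}$ and $B(R)=\mathcal O(\mathcal Y_R)$.

The affinoid
$$\mathcal Y_{R,J}=\{|p|^{2q/3}\leq|[p^\flat]|\leq|p|^{2/3}\}$$
is a fundamental domain for $\varphi$. We write $B_J(R)$ for its ring of functions. It contains the divisor $\infty$ cut out by a generator $\xi$ of the kernel of $\theta:W_{\mathcal O_k}(R^{\flat+})\to R^+$. The completion along $\infty$ is $B^+_{\rm dR}(R)$. Put
$$u=\log([p^\flat]/p)\in B^+_{\rm dR}(\mathbb C_p).$$

A matrix $Q\in\mathrm{GL}_\rho(B_J(R))$ defines a vector bundle on $\mathrm{FF}_R$. Its sections are the $e\in B_J(R)^\rho$ that satisfy $\varphi(e)=Qe$ on the boundary component where both sides are defined. Suppose given also $P\in\mathrm{GL}_\rho(B^+_{\rm dR}(R))$ and integers $n_i\geq0$. The local sections whose expansion at $\infty$ lies in $P\operatorname{diag}(\xi^{n_i})B^+_{\rm dR}(R)^\rho$ form another vector bundle [SW20, Lemma 5.2.9]. Both constructions commute with base change.

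We use the following known results.

**Theorem 4.1.**

1. *The Harder–Narasimhan polygon of a bundle on $\mathrm{FF}_R$ is upper semicontinuous on $\operatorname{Spa}(R,R^+)$, and is invariant under extension of the perfectoid base field. In particular, the locus where all slopes are negative is open, and the fibres over this locus have no nonzero section* [KL15, §7.4], [FS21, §II.2].
2. *Let $E\supset k$ be a complete discretely valued field with perfect residue field $\kappa_E$, and let $C=\widehat{\bar E}$. Then $B_{\rm dR}(C)^{\operatorname{Gal}(\bar E/E)}=E$. Moreover $u$ is transcendental over the field generated by $W_{\mathcal O_k}(\bar\kappa_E)$ and the spaces $B(C)^{\varphi^a=\pi^b}$, for $a\geq1$ and $b\in\mathbb Z$.*

For the last assertion, these spaces lie in $k\cdot B^+_{\rm cris}$ [FF18, §§1.10, 4.1], and $u$ is transcendental over $\operatorname{Frac}B_{\rm cris}$ [Fon94, Théorème 4.2.4].

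### 4.2. Filtered modules

We keep the notation of §3.4. We put $\partial=d/dT$ and now write $\nabla$ for $\nabla_\partial$.

**Definition 4.2.** A *filtered module* is a finite-dimensional representation $M$ of $U$ over $k$, together with:

- $\Phi\in\mathrm{GL}(M)$ such that $\Phi(ym)=\Phi(y)\Phi(m)$ for $y\in U$;
- a nilpotent operator $N$ which commutes with $U$ and satisfies $\Phi N=qN\Phi$;
- subspaces $M_0\subset M_1\subset\cdots$ of $M_H=M\otimes H$, with $M_i=M_H$ for large $i$ and $\nabla M_i\subset M_{i+1}$.

Its *degree* is the integer
$$\deg M=v_k(\det\Phi)-\sum_{i\geq0}\dim_H(M_H/M_i).$$
A *subobject* is a $k$-subspace stable under $U$, $\Phi$ and $N$, with the induced filtration. We call $M$ *negative* if all its nonzero subobjects have negative degree.

Quotients carry the image filtration. With these conventions the degree is additive in short exact sequences.

Let $C\supset\mathbb C_p$ be a completed algebraic closure of $H$, and let $T^\flat\in C^\flat$ be a compatible system of roots of $T$. The reduction of $T$ is a $p$-basis of $\kappa$. Hence the completion $H_\infty$ of $H(T^{1/p^\infty})$ is $W_{\mathcal O_k}(\kappa^{\rm perf})[1/\pi]$. This gives an embedding
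$$\iota:H\subset H_\infty\longrightarrow W_{\mathcal O_k}(\mathcal O_C^\flat)[1/\pi],\qquad\iota(T)=[T^\flat],\quad\theta\iota=\mathrm{id},\quad\iota\phi=\varphi\iota.$$

Let $\mathcal E^0(M)$ be the bundle on $\mathrm{FF}_C$ defined by $Q=\iota(h)\Phi$. Since $U$ is unipotent, its degree is $v_k(\det\Phi)$. Let $\mathcal E(M)\subset\mathcal E^0(M)$ be the modification defined by the lattice
$$\exp(-uN)\,\Xi(M),\qquad\Xi(M)=\sum_{i\geq0}\xi^i\,\iota(M_i)\,B^+_{\rm dR}(C).$$
Then $\deg\mathcal E(M)=\deg M$. If $M'$ is a subobject, a basis of $M_H$ adapted both to $M'_H$ and to the filtration shows that $\mathcal E(M')$ is a saturated subbundle of $\mathcal E(M)$.

### 4.3. The slopes of $\mathcal E(M)$

**Theorem 4.3.** *If $M$ is negative, all Harder–Narasimhan slopes of $\mathcal E(M)$ are negative.*

*Proof.* We show that the first step $\mathcal G$ of the Harder–Narasimhan filtration comes from a subobject.

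*Galois symmetry.* Let $\sigma\in\operatorname{Gal}(\bar H/H)$. Put $\eta_\sigma=\sigma[T^\flat]-[T^\flat]$ and $c_\sigma=\sigma u-u=\log[\sigma p^\flat/p^\flat]$, so that $c_\sigma\in B(C)^{\varphi=q}$. For $f\in H$, write $f(T+\eta)=\sum\partial^if\,\eta^i/i!$. Uniqueness of étale lifts gives $\sigma\iota(f)=\sum\iota(\partial^if)\,\eta_\sigma^i/i!$.

Let $G(\eta)\in U(H[[\eta]])$ be the solution of $G'=(\omega/dT)(T+\eta)\,G$ with $G(0)=1$. It is obtained from bounded series by finitely many integrations, so it converges for $|\eta|<1$. Since $|\eta_\sigma|<1$ on $\mathcal Y_C$, the element $G_\sigma=\iota(G)(\eta_\sigma)$ of $U(B(C))$ is defined. The relation $\phi^*\omega=dh\,h^{-1}+h\Phi(\omega)h^{-1}$ and Taylor's formula give
$$\varphi(G_\sigma)=\sigma\iota(h)\,\Phi(G_\sigma)\,\iota(h)^{-1},\qquad G_\sigma^{-1}\sigma\iota(m)=\sum_{i\geq0}\iota(\nabla^im)\frac{\eta_\sigma^i}{i!}\quad(m\in M_H).\tag{4.1}$$

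By the first formula and $\Phi N=qN\Phi$, the map $e\mapsto\exp(c_\sigma N)G_\sigma^{-1}\sigma(e)$ is a $\sigma$-semilinear automorphism of $\mathcal E^0(M)$. By the second formula and $\nabla M_i\subset M_{i+1}$, it sends $\mathcal E(M)$ into itself. Comparing degrees, it is an automorphism of $\mathcal E(M)$, so it preserves $\mathcal G$.

*Descent to a subrepresentation.* Let $\widehat{\mathcal G}\subset M\otimes B_{\rm dR}(C)$ be the subspace spanned by $\mathcal G$ at $\infty$, and put $V=\exp(uN)\widehat{\mathcal G}$. Then $V$ is stable under all the maps $e\mapsto G_\sigma^{-1}\sigma(e)$.

If $\sigma$ fixes $H_\infty$, then $G_\sigma=1$. So the reduced echelon basis of $V$ is defined over $H_\infty$, by Theorem 4.1(2). For arbitrary $\sigma$ we have $G_\sigma\equiv1\bmod\xi$. Reducing modulo $\xi$ and using $C^{\operatorname{Gal}(\bar H/H)}=H$ [Ax70], we see that this basis is defined over $H$. Thus $V$ is spanned by $\iota(V_0)$ for a subspace $V_0\subset M_H$.

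Choose $\sigma$ that moves $T^\flat$. Then $\eta_\sigma$ has a simple zero at $\infty$, and (4.1) modulo $\xi^2$ shows that $\nabla V_0\subset V_0$. By Lemmas 2.2 and 3.3, $V_0=M'_H$ for a subrepresentation $M'\subset M$.

*Stability under $N$ and $\Phi$.* Write $\det\mathcal G\simeq\mathcal O(d)$. Its inclusion in an exterior power of $\mathcal E^0(M)$ is given by a nonzero vector $w\in\bigwedge^\bullet M\otimes B(C)$ with $\varphi(w)=\pi^{-d}\iota(h)\Phi w$. By the Dieudonné–Manin classification over $W_{\mathcal O_k}(\bar\kappa)[1/\pi]$, the coordinates of $w$ lie in the field of Theorem 4.1(2).

On the other hand, $w$ is a Plücker vector of $\exp(-uN)M'$, so the ratios of its coordinates lie in $k(u)$. Since $u$ is transcendental, these ratios lie in $k$. Hence $\exp(-uN)$ preserves $M'\otimes k(u)$, and $NM'\subset M'$. Now $w$ is a multiple of a Plücker vector of $M'$. As $h$ preserves $M'$, the equation for $w$ gives $\Phi M'=M'$.

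So $M'$ is a subobject and $\mathcal G=\mathcal E(M')$, which has negative degree. ∎

## 5. Common zeros near a point of type 2

### 5.1. Statement of the main result

Let $z\in X(\bar k)$. Since $\mathcal S_{\bar z}=\mathcal O_{\bar z}\otimes K$, a section of $\mathcal S_X$ has a value at each pair $(z,\lambda_0)$, where $\lambda_0$ is the image of $\lambda$ under a $k$-algebra map $K\to\bar k$. A *zero* is a pair at which this value vanishes. The precise form of Theorem B is the following.

**Theorem 5.1.** *Let $x$ be a standard point, and let $F_1,\dots,F_a\in\mathscr P$ generate an ideal $I$ of height at least $2+\delta$. Then $F_1(j),\dots,F_a(j)$ have no common zero $(z,\lambda_0)$ with $z$ in a sufficiently small neighbourhood of $x$.*

Put $g=\dim U$. If $I=\mathscr P$, there is nothing to prove. We may therefore assume that $g\geq2$, so that $x$ is of type 2.

Suppose that the theorem fails. Since $x$ has a countable basis of neighbourhoods, there is a sequence of common zeros $(z_r,\lambda_r)$ with $z_r\to x$. We pass to subsequences freely.

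The situation is unchanged if we enlarge $k$ or replace $j$ by $jc$. We may also enlarge $D$. Indeed, the $\omega_i$ extend to a basis for the larger divisor, the new group surjects onto $U$, the map $j$ lifts, and $\mathscr P$ is replaced by a polynomial ring over $\mathscr P$. We may thus assume that Proposition 3.5 applies and that we are in one of two cases.

- **Case (a).** The $z_r$ lie in distinct residue classes, disjoint from $D$, on which $j$ is analytic. We put $j^{\rm an}=j$ and $N_0=0$.
- **Case (b).** The $z_r$ lie in the annulus of Proposition 3.5(b), and $v(T(z_r))\to0$ in $\mathbb R$.

Put $s_r=v(T(z_r))\in\mathbb Q\subset k$. Near $z_r$, the function $j_0=j^{\rm an}\exp(\log T\cdot N_0)$ is analytic and satisfies $dj_0\,j_0^{-1}=\omega$. We have
$$j(z_r,\lambda_r)=j_0(z_r)\exp(s_r\lambda_rN_0).\tag{5.1}$$

### 5.2. A first reduction

We first replace the equations $F_i$ by linear conditions.

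A filtered module decomposes as $M=\bigoplus M^\mu$ according to the valuations $\mu=v_k(\alpha)$ of the eigenvalues $\alpha$ of $\Phi$. Given an integer $c$, call an $\mathcal O_k$-lattice in $M$ *admissible* if it is compatible with this decomposition and stable under the $Z_i$, $N$, $\pi^c\Phi$ and $\pi^c\Phi^{-1}$.

**Lemma 5.2.** *There are a connected affinoid neighbourhood $W$ of $x$, a finite-dimensional $k$-subspace $E\subset\mathcal O(W)$, an integer $c$ and, for large $r$, negative filtered modules $M^{(r)}$ of bounded dimension, with the following properties.*

1. *$M^{(r)}$ has an admissible lattice.*
2. *There are finitely many vectors $b_{r,\alpha}\in M^{(r)}\otimes E$ such that $M_i^{(r)}$ is spanned by the $\nabla^lb_{r,\alpha}$ with $l\leq i$.*
3. *There is a nonzero vector $1_r\in M^{(r)}$ with $\Phi1_r=1_r$ and $N1_r=s_rN_01_r$, such that $j_0(z_r)1_r$ is a $\bar k$-linear combination of the $b_{r,\alpha}(z_r)$.*

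*Proof.* Let $\mathfrak a$ be the augmentation ideal of the enveloping algebra $\mathcal U(\mathfrak u)$. For an integer $m$, put $M=\mathcal U(\mathfrak u)/\mathfrak a^{m+1}$ and $d_m=\dim M$. The group $U$ maps to the units of $M$ and acts by left multiplication, and $\Phi$ acts as an algebra automorphism. The Poincaré–Birkhoff–Witt theorem gives $d_m\geq C_1m^g$. Every eigenvalue of $\Phi$ on $M$ is a product of at most $m$ eigenvalues on $U^{\rm ab}$, so $v_k(\det\Phi)\leq C_2md_m$. Here and below, the $C_i$ are positive constants independent of $m$.

The ring $\mathscr P/I$ has dimension at most $g-2$. Consider the polynomials of degree at most $m$ in $\lambda$ and the exponential coordinates of $U$. Modulo $I$, they lie in the $\mathcal O_x$-span of some elements $G_1,\dots,G_\nu$ of $\mathscr P$, with $\nu\leq C_3m^{g-2}$.

Let $y$ be the tautological point of $U$ and $s$ an indeterminate. The element $y\exp(-s\lambda N_0)$ of $M\otimes\mathscr P[s]$ has degree at most $m$ in the above variables. Hence
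$$y\exp(-s\lambda N_0)\equiv\sum_{\alpha=1}^\nu G_\alpha\,b_\alpha(s)\pmod I,\qquad b_\alpha(s)\in M\otimes\mathcal O_x[s].$$
This congruence involves finitely many germs at $x$, so it holds over some $W$. Evaluating it at the zero $(z_r,\lambda_r)$ with $s=s_r$, and using (5.1), we get
$$j_0(z_r)\in\sum_\alpha\bar k\cdot b_\alpha(s_r)(z_r).\tag{5.2}$$
Let $E$ be the $k$-span of the coordinates of the coefficients of the $b_\alpha(s)$.

For each $r$, let $N$ be right multiplication by $s_rN_0$, and let $M_i$ be the $H$-span of the $\nabla^lb_\alpha(s_r)$ with $l\leq i$. By Lemma 2.2, the union of the $M_i$ comes from a subrepresentation of $M$. By (5.2) this subrepresentation contains $1$, so it is all of $M$. We have thus defined a filtered module. Since $\dim M_i\leq(i+1)\nu$,
$$\deg M\leq C_2md_m-\Big\lfloor\frac{d_m}{2\nu}\Big\rfloor\frac{d_m}2.$$
As $d_m/\nu\geq C_4m^2$, we can fix $m$ so that $\deg M<0$ for every $r$.

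Among the subobjects of maximal degree, choose one, $M^+$, of maximal dimension. Then $M^+\neq M$, and $M^{(r)}=M/M^+$ is negative. Let $1_r$ and $b_{r,\alpha}$ be the images of $1$ and $b_\alpha(s_r)$. The vector $1_r$ is nonzero because $1$ generates $M$. This proves properties 2 and 3.

For property 1, choose bases of the $M^\mu$ adapted to the $\mathfrak a$-adic filtration. Multiply each basis vector of filtration degree $i$ by $\pi^{-li}$, where $l\geq0$. The operators $\Phi^{\pm1}$ preserve the filtration, so their matrices remain bounded independently of $l$. This fixes $c$. The $Z_i$ and $N$ raise the filtration degree, so their matrices are integral when $l$ is large in terms of $r$. The image of the resulting lattice in $M^{(r)}$ is admissible. ∎

We shrink $W$ so that $h$ and $\omega$ are defined on it and neither $T$ nor $dT$ vanishes on it.

### 5.3. A second reduction

We may assume that $\rho=\dim M^{(r)}$ and $\rho_i=\dim M_i^{(r)}$ are independent of $r$. The filtration increases strictly until it is everything, so $\rho_i=\rho$ for $i\geq\rho$. By Lemma 5.2(2), there is a finite-dimensional $k$-space $E'\subset\mathcal O(W)$ such that, in any $k$-basis of $M^{(r)}$, each $M_i^{(r)}$ has a Plücker vector with coordinates in $E'$. Multiplying by a power of $\pi$, we normalize this vector to have norm 1 over $H$.

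**Lemma 5.3.** *After passing to a subsequence, there are bases of the $M^{(r)}$ in which the matrices of $Z_i$, $N$ and $\Phi^{\pm1}$ converge, the normalized Plücker vectors converge, and the limit is a negative filtered module $M^{(\infty)}$.*

*Proof. Choice of the lattice.* Fix $r$, write $M=M^{(r)}$, and let $\Lambda_0$ be an admissible lattice. For a lattice $\Lambda$, let $\Lambda_{(i)}$ be the image of $\Lambda\otimes_{\mathcal O_k}\mathcal O_H$ in $M_H/M_i$. Put $\varepsilon=1/(\rho+1)$. For admissible $\Lambda\supset\Lambda_0$, define
$$\chi(\Lambda)=\sum_\mu(\mu+\varepsilon)\operatorname{length}(\Lambda^\mu/\Lambda_0^\mu)-\sum_{i\geq0}\operatorname{length}(\Lambda_{(i)}/\Lambda_{0,(i)}).$$
Sums and intersections of admissible lattices are admissible. The image of a sum is the sum of the images, and the image of an intersection is contained in the intersection of the images. Therefore
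$$\chi(\Lambda+\Lambda')+\chi(\Lambda\cap\Lambda')\geq\chi(\Lambda)+\chi(\Lambda').\tag{5.3}$$

We claim that $\chi$ attains a maximum. By (5.3), among the admissible lattices between $\Lambda_0$ and $\pi^{-l}\Lambda_0$ there is a largest maximizer $\Lambda_l$ of $\chi$, and $\Lambda_l\subset\Lambda_{l+1}$. If this sequence stabilizes, the claim follows.

Suppose that it does not, and let $M'$ be the largest $k$-subspace of $\Lambda_\infty=\bigcup\Lambda_l$. Since $\mathcal O_k$ is complete, $\Lambda_\infty/M'$ is finitely generated. Hence $M'\neq0$, and $M'$ is a subobject. Choose $l_0$ with $\Lambda_{l_0}+M'=\Lambda_\infty$, and put $\Gamma_l=\Lambda_l\cap M'$. For $l\geq l_0$ we have $\Lambda_l=\Lambda_{l_0}+\Gamma_l$.

The lattices $\Gamma_l$ exhaust $M'$. So, for large $l$, the lattice $\pi\Gamma_l$ contains $\Lambda_{l_0}\cap M'$, and its image in $M_H/M_i$ contains the intersection of $\Lambda_{l_0,(i)}$ with the image of $M'_H$. For such $l$,
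$$\chi(\Lambda_l)-\chi(\Lambda_{l_0}+\pi\Gamma_l)=\deg M'+\varepsilon\dim M'.$$
The right side is negative, because $\deg M'\leq-1$. This contradicts the choice of $\Lambda_l$ and proves the claim.

*Passage to the limit.* For each $r$, choose a lattice $\Lambda^{(r)}$ which maximizes $\chi$. Identify it with $\mathcal O_k^\rho$ by a basis adapted to the decomposition by $\mu$. Since $k$ is locally compact and $E'$ has finite dimension, we may assume that this decomposition is independent of $r$ and that the matrices and Plücker vectors converge. The conditions of Definition 4.2 are closed, because $\partial$ is continuous on $H$. So the limit is a filtered module $M^{(\infty)}$, with the same decomposition by $\mu$.

Fix $r$ so large that the matrices of $Z_i$, $N$, $\pi^c\Phi^{\pm1}$ and the normalized Plücker vectors are congruent to their limits modulo $\pi$. Let $M'\neq0$ be a subobject of $M^{(\infty)}$, and put $\Gamma=M'\cap\mathcal O_k^\rho$. The congruences show that $\widetilde\Lambda=\Lambda^{(r)}+\pi^{-1}\Gamma$ is admissible in $M^{(r)}$.

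The length of $\widetilde\Lambda_{(i)}/\Lambda^{(r)}_{(i)}$ is the rank of the map $\Gamma\otimes_{\mathcal O_k}\kappa\to\Lambda^{(r)}_{(i)}/\pi$. This map is the same for $M^{(r)}$ and for $M^{(\infty)}$, so its rank is at most $\dim(M'_H/M'_i)$. Hence
$$0\geq\chi(\widetilde\Lambda)-\chi(\Lambda^{(r)})\geq\deg M'+\varepsilon\dim M',$$
and $\deg M'<0$. ∎

Order the basis so that, for every $i$, the Plücker coordinate of $M_i^{(\infty)}$ attached to the first $\rho_i$ basis vectors is nonzero. Write $\Delta_{i,r}$ for this coordinate of $M^{(r)}_i$. We have $\Delta_{i,r}\to\Delta_{i,\infty}$ in $E'$ and $z_r\to x$, so
$$|\Delta_{i,r}(z_r)|\longrightarrow|\Delta_{i,\infty}(x)|>0.\tag{5.4}$$

For large $r$, and for $r=\infty$, the echelon bases of the $M_i^{(r)}$ give a lower unitriangular matrix $P_r$ whose first $\rho_i$ columns span $M_i^{(r)}$. Up to sign, its entries are Plücker coordinates divided by some $\Delta_{i,r}$. By (5.4), we may assume that $P_r$ is regular at $z_r$.

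### 5.4. End of the proof of Theorem 5.1

*The bundle at $z_r$.* Choose a compatible system $T_r^\flat\in\mathbb C_p^\flat$ of roots of $T(z_r)$. For large $r$, the substitution $T\mapsto[T_r^\flat]$ defines a morphism $\mathcal Y_{\mathbb C_p,J}\to W$ which sends $\infty$ to $z_r$.

In case (a), its image lies in the residue class of $z_r$. This class is an open disc over an unramified extension of $k$, which we embed in the Witt vectors by means of $z_r$. In case (b), the image lies in the annulus $2s_r/3\leq v(T)\leq2qs_r/3$.

Write $\iota_r$ for the pullback of functions. It is defined on the coordinates of $j^{\rm an}$, and it intertwines $\phi$ with $\varphi$. Recall that $\bar k$ embeds canonically in $B^+_{\rm dR}(\mathbb C_p)$. The image of $\iota_r(f)$ in this ring is the Taylor series of $f$ at $z_r$, evaluated at
$$T-T(z_r)=\tau_r:=[T_r^\flat]-T(z_r)\in\xi B^+_{\rm dR}(\mathbb C_p).$$

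Let $\mathcal E_r$ be the bundle on $\mathrm{FF}_{\mathbb C_p}$ given by the matrix $\iota_r(h)\Phi$ on $M^{(r)}$ and by the lattice $\exp(-uN)\,\Xi_r$, where
$$\Xi_r=\iota_r(P_r)\operatorname{diag}(\xi^{n_1},\dots,\xi^{n_\rho})\,B^+_{\rm dR}(\mathbb C_p)^\rho,\qquad n_l=\min\{i:l\leq\rho_i\}.$$

**Lemma 5.4.** *For large $r$, the bundle $\mathcal E_r$ has a nonzero section.*

*Proof.* Choose an integer $l\geq1$ such that $ls_r\in\mathbb Z$ and $y=(T_r^\flat)^l/(p^\flat)^{ls_r}$ is a principal unit. Put $\ell_r=l^{-1}\log[y]\in B(\mathbb C_p)^{\varphi=q}$. In $B^+_{\rm dR}(\mathbb C_p)$ we have
$$\log T(z_r)+\log\big([T_r^\flat]/T(z_r)\big)=\ell_r+s_ru.\tag{5.5}$$
Define
$$e_r=\iota_r(j^{\rm an})\exp(\ell_rN_0)\,1_r.$$
This vector is nonzero, and $\varphi(e_r)=\iota_r(h)\Phi e_r$ by Proposition 3.5.

It remains to check the condition at $\infty$. Since $N$ commutes with $U$ and $N1_r=s_rN_01_r$, formula (5.5) shows that $\exp(uN)e_r$ is the Taylor series of $j_01_r$ at $z_r$, evaluated at $\tau_r$. By Lemma 5.2(3), there is a $\bar k$-linear combination $b$ of the $b_{r,\alpha}$ with $b(z_r)=j_0(z_r)1_r$. As $j_01_r$ is horizontal,
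$$j_01_r=\sum_{i\geq0}\frac{(T(z_r)-T)^i}{i!}\,\nabla^ib.$$
The coordinates of $P_r^{-1}\nabla^ib_{r,\alpha}$ of index greater than $\rho_i$ are meromorphic functions on $W$ which vanish in $H$. They therefore vanish identically. Hence, after evaluation at $\tau_r$, every term of the series lies in $\Xi_r$. ∎

*The family.* Discard finitely many indices, so that all of the above holds for every $r$. Let $R^+=\prod_r\mathcal O_{\mathbb C_p}$, $R=R^+[1/p]$ and $S=\operatorname{Spa}(R,R^+)$. This is an affinoid perfectoid space, and $W_{\mathcal O_k}(R^{\flat+})=\prod_rW_{\mathcal O_k}(\mathcal O^\flat_{\mathbb C_p})$.

The maps $\iota_r$ assemble into a continuous homomorphism $\iota_R:\mathcal O(W)\to B_J(R)$. To see this, let $f\in\mathcal O(W)$ be power-bounded. In case (a), every $\iota_r(f)$ lies in $W_{\mathcal O_k}(\mathcal O^\flat_{\mathbb C_p})$. In case (b), expand $f$ as a Laurent series in $T$. Its non-negative part has coefficients in $\mathcal O_k$, so it again gives an element of the product. Its negative part converges on some region $v(T)\leq\epsilon'$ with $\epsilon'>0$ depending only on $W$. Since $s_r\to0$ in $\mathbb R$, we may assume that $2qs_r/3\leq\epsilon'$ for all $r$, and this part then converges in $B_J(R)$.

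A bounded sequence in $k$ defines an element of $W_{\mathcal O_k}(R^{\flat+})[1/\pi]$. By Lemma 5.3, the matrices $\iota_r(h)\Phi$ therefore assemble into an element of $\mathrm{GL}_\rho(B_J(R))$. In the same way, the matrices of $N$ and the Plücker coordinates assemble into elements defined over $B_J(R)$. By (5.4), the element $(\iota_r\Delta_{i,r})_r$ is a unit in $B^+_{\rm dR}(R)$. So the matrices $\exp(-uN)\iota_r(P_r)$ assemble into an element of $\mathrm{GL}_\rho(B^+_{\rm dR}(R))$. We obtain a vector bundle $\mathcal E$ on $\mathrm{FF}_R$ whose fibre at the $r$-th point is $\mathcal E_r$.

*The limit fibre.* Let $\mathfrak U$ be a non-principal ultrafilter on the set of indices. The intersection of the open and closed subsets of $S$ defined by the members of $\mathfrak U$ is $\operatorname{Spa}(\mathcal C,\mathcal C^+)$. Here $\mathcal C$ is the Banach ultrapower of $\mathbb C_p$, a complete algebraically closed field.

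Since $z_r\to x$, evaluation at $(z_r)_r$ induces an isometric embedding $H\subset\mathcal C$. The $T_r^\flat$ give a compatible system $T^\flat$ of roots of $T$. Let $C\subset\mathcal C$ be the completed algebraic closure of $H$.

The map $\mathcal O(W)\to B_J(\mathcal C)$ induced by $\iota_R$ equals the map $\iota$ of §4.2. Indeed, $B_J(\mathcal C)$ injects into $B^+_{\rm dR}(\mathcal C)$, and the two maps agree on $T$ and modulo $\xi$. By Hensel's lemma they agree on the rational functions regular on $W$, and these are dense in $\mathcal O(W)$.

The fibre of $\mathcal E$ over $\mathcal C$ is therefore the base change of $\mathcal E(M^{(\infty)})$. By Lemma 5.3 and Theorem 4.3, all its slopes are negative. By Theorem 4.1(1), the same holds on an open subset of $S$ containing $\operatorname{Spa}(\mathcal C,\mathcal C^+)$. By quasi-compactness, this open subset contains the $r$-th point for every $r$ in some member of $\mathfrak U$. This contradicts Lemma 5.4 and proves Theorem 5.1. ∎

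## 6. Coherence of the sheaf of iterated integrals

The aim of this section is to prove Theorem A. We check the exactness of a free resolution first at the rigid points, and then at the other points.

### 6.1. Heights at rigid points

Let $x$ be a standard point. It has a basis of geometrically connected open neighbourhoods $W$ such that $W\setminus\{x\}$ is a disjoint union of open discs and annuli over finite extensions of $k$. In this section $W$ is such a neighbourhood, on which $\omega$ and $j$ are defined. Put $\mathscr P_W=\mathcal O(W)\otimes\mathcal O(U)\otimes K$. For $z\in W(\bar k)$, evaluation at $j$ maps $\mathscr P_W$ to the regular ring $\mathcal S_{\bar z}=\mathcal O_{\bar z}\otimes K$.

**Proposition 6.1.** *Let $I\subset\mathscr P_W$ be a finitely generated ideal such that $I\mathscr P$ has height at least $i$. After shrinking $W$, the ideal $I\mathcal S_{\bar z}$ has height at least $i$ for every $z\in W(\bar k)$.*

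*Proof.* Let $t$ be a uniformizer of $\mathcal O_{\bar z}$, and put $F=\operatorname{Frac}(\mathcal O(W)\otimes\bar k)$. The ideal generated by $I$ in $F\otimes\mathcal O(U)\otimes K$ has the same height as $I\mathscr P$, since heights in polynomial rings are invariant under extension of the ground field.

Near $z$, write $j=j_1c$ with $j_1\in U(\mathcal O_{\bar z})$ and $c\in U(\bar k\otimes K)$. Evaluation at $j_1$ maps $F\otimes\mathcal O(U)$ to the field $\mathcal O_{\bar z}[1/t]$. This map is injective by Lemma 2.2, hence flat. Right translation by $c$ is an automorphism of $F\otimes\mathcal O(U)\otimes K$. It follows that evaluation at $j$ is a flat map
$$F\otimes\mathcal O(U)\otimes K\longrightarrow\mathcal S_{\bar z}[1/t].$$
Flat maps do not decrease heights. So every prime of $\mathcal S_{\bar z}$ which contains $I$ but not $t$ has height at least $i$.

It remains to consider the primes containing $I$ and $t$. If $i\leq1$, there is nothing to prove. If $i\geq2+\delta$, Theorem 5.1 shows that there is no such prime once $W$ is small. The remaining case is $\delta=1$ and $i=2$, where we must exclude $I\mathcal S_{\bar z}\subset(t)$. Choose $\lambda_1\in k$ such that $\lambda-\lambda_1$ lies in no minimal prime of $I\mathscr P$. Then $I\mathscr P+(\lambda-\lambda_1)$ has height at least 3, and Theorem 5.1 applied to this ideal gives the result. ∎

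### 6.2. Proof of Theorem A

Let $f_1,\dots,f_a$ be sections of $\mathcal S_X$ over a curve étale over $X$, which we rename $X$, and let $x\in X$. We must show that their sheaf of relations is finitely generated on an étale neighbourhood of $x$.

Suppose first that $x$ is of type 1 or 4. By Proposition 3.4, we may assume that the $f_i$ lie in $\mathcal O(V)\otimes K$ for an affinoid neighbourhood $V$ of $x$. This ring is Noetherian. By Corollary 3.2, the stalks of $\mathcal S_X$ at interior points of $V$ are flat over it. So the relations over this ring generate all the relations.

Suppose now that $x$ is of type 2 or 3. By Proposition 3.4, we may assume that $x$ is standard and that $f_i=F_i(j)$ with $F_i\in\mathscr P$. Choose a finite free resolution
$$0\to C_l\to\cdots\to C_2\to C_1=\mathscr P^a\xrightarrow{(F_1,\dots,F_a)}C_0=\mathscr P$$
of $\mathscr P/(F_1,\dots,F_a)$. For small $W$, it comes from a complex $C_\bullet$ over $\mathscr P_W$. It is enough to prove that, after shrinking $W$,
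$$H_1(C_\bullet\otimes_{\mathscr P_W}\mathcal S_{\bar y})=0\quad\text{for all }y\in W.\tag{6.1}$$

*The point $x$.* Here (6.1) holds because $\mathcal S_{\bar x}$ is flat over $\mathscr P$.

*Rigid points.* We use the Buchsbaum–Eisenbud criterion [BE73]. A finite free complex over a regular ring is acyclic if and only if, for each $i\geq1$, the minors of the $i$-th differential of the expected size generate an ideal of height at least $i$. Apply Proposition 6.1 to these finitely many ideals. After shrinking $W$, we obtain (6.1) at every rigid point. We now fix $W$.

*Other points away from the skeleta of the annuli.* Such a point $y$ has an étale neighbourhood which is an open disc. So $j\in U(\mathcal O(V)\otimes K)$ for an affinoid neighbourhood $V$ of a preimage of $y$. The module $H_1(C_\bullet\otimes_{\mathscr P_W}(\mathcal O(V)\otimes K))$ is finitely generated, and it vanishes above every rigid point of $V$. Since $\mathcal O(V)$ is a Jacobson ring, it is zero. Corollary 3.2 then gives (6.1).

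*Points on a skeleton.* Let $y$ lie on the skeleton of an annulus of $W\setminus\{x\}$, with coordinate $T$. By Lemma 2.1, the coordinates of $j$ on this annulus are polynomials in $L=\operatorname{Log}T$ with coefficients in $\mathcal O\otimes K$. By Corollary 3.2, it suffices to show that $H_1$ vanishes over $\mathcal O_{\bar y}[L]\otimes K$.

Suppose that it does not. Since $\mathcal O_{\bar y}$ is algebraically closed, the support of $H_1$ contains a point $L=\alpha$, $\lambda=\beta$ with $\alpha,\beta\in\mathcal O_{\bar y}$. Here $\beta=\lambda$ if $K=k$. In a suitable étale neighbourhood, choose a connected affinoid neighbourhood $V$ of a preimage of $y$ on which $\alpha$ and $\beta$ are defined. Let $\mathsf H$ be the first homology of the complex over $\mathcal O(V)[L]\otimes K$. Its support is closed, so it contains the whole section $L=\alpha$, $\lambda=\beta$.

Let $z$ be a rigid point of $V$. The ring $\mathcal S_{\bar z}$ is the quotient of $\mathcal O_{\bar z}[L]\otimes K$ by the non-zero-divisor $L-\operatorname{Log}T$. Hence $\mathsf H_{\bar z}/(L-\operatorname{Log}T)\mathsf H_{\bar z}$ injects into $H_1(C_\bullet\otimes_{\mathscr P_W}\mathcal S_{\bar z})$, which is zero. By Nakayama's lemma,
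$$\log T(z)+v(T(z))\,\beta(z)-\alpha(z)\neq0.\tag{6.2}$$

Now the interior of $V$ contains a point of type 2 lying over the skeleton. So $V$ contains an open disc which maps onto a residue disc of a circle $|T|=\text{constant}$. On this disc, $\alpha$ and $\beta$ are bounded and $\log T$ is unbounded. The left side of (6.2) is thus an unbounded analytic function on an open disc, and such a function has a zero. This contradiction proves (6.1), and with it the coherence of $\mathcal S_X$ for the étale topology.

*The usual topology.* We may choose the étale neighbourhood above to be finite Galois over an open neighbourhood of the original point, with free structure sheaf. Let $(w_i)$ be a basis of this sheaf and $(w_i^*)$ the dual basis for the trace form. Every relation $\varrho$ equals $\sum w_i^*\operatorname{Tr}(w_i\varrho)$. So finitely many relations defined on the open neighbourhood generate all the étale stalks of the sheaf of relations. Taking Galois invariants, we see that they also generate its ordinary stalks. ∎
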